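\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype,enumitem}
\usepackage[a4paper,top=3cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label=\textup{(\alph*)},leftmargin=*,itemsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
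\newcommand{\cK}{\mathcal{K}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Del}{\overline{\Delta}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\im}{im}

\title[Sharp generalized BG inequalities]
{Sharp generalized Bogomolov--Gieseker inequalities\\ via Cartier descent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F08 (Primary); 14G17, 14J60 (Secondary)}
\keywords{Tilt-stability, Bayer--Macr\`i--Toda inequality, Frobenius morphism,
$p$-curvature}

\begin{document}

\begin{abstract}
Let $(X,H)$ be a polarized smooth projective variety of dimension $\geq3$ in
characteristic zero, and let $\tau\geq0$ be such that $T_X\langle\tau H\rangle$
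is nef. We prove that the Bayer--Macr\`i--Toda inequality needs no correction
when $\alpha\geq\tau/2$, for any $B$-field, and that for smaller $\alpha$ it
holds with the correction $\frac1{24}(\tau^2-4\alpha^2)\sqrt{\Del}$. The
threshold and the correction are optimal in every dimension. This gives the
sharp form of a theorem of Li, Liu, Perry and Zhao.

As an application, the original Bayer--Macr\`i--Toda inequality holds at all
parameters on every variety with nef tangent bundle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bayer, Macr\`i and Toda conjectured an upper bound for $\ch_3$ of a
tilt-semistable object on a threefold \cite{BMT,BMS}. This \emph{BMT
inequality} is true on $\PP^3$ \cite{Mac}, on Fano threefolds of Picard number
one \cite{Li:Fano}, on abelian threefolds \cite{BMS}, and in a number of other
cases. It fails in general \cite{Sch}; divisors with negative normal bundle are
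a source of counterexamples \cite{MS}. Li, Liu, Perry and Zhao recently showed
that on any polarized smooth projective variety $(X,H)$ of dimension $n\geq3$
in characteristic zero, the failure is at most $\mathsf C\sqrt{\Del}$
\cite[Theorem 1.1]{LLPZ}, which answers a question of \cite{BMSZ}. Their
constant is
\begin{equation}\label{eq:old}
 \mathsf C=\tfrac83(nu+v)^2,
\end{equation}
where $u>0$ and $v\geq0$ are integers for which $\Omega_X(uH)$ and
$\omega_X^{-1}(vH)$ are globally generated. It is positive for every $X$ and at
every volume.

In this paper we find the optimal correction in terms of the negativity of the
tangent bundle. It decreases with the volume and vanishes from an explicit point
on.

\subsection{Main theorem}
Let $(X,H)$ be as above, over a field of characteristic $0$. For
$B\in\NS(X)_\RR$ put $\ch^B=e^{-B}\ch$ and $v_i^B=H^{n-i}.\ch_i^B$. The
discriminant and the tilt-slope on the tilted heart $\Coh^{H,B}(X)$ are
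\[
 \Del_B=(v_1^B)^2-2v_0^Bv_2^B,\qquad
 \nu_{\alpha,B}=\frac{v_2^B-\frac{\alpha^2}2v_0^B}{v_1^B},
\]
where $\alpha>0$ and the slope is $+\infty$ if $v_1^B=0$. Define
\[
 \tau=\tau(X,H)\coloneqq\inf\left\{\frac jk\;\middle|\;
 \begin{array}{l}j\geq0,\ k\geq1,\text{ and }\Sym^kT_X\otimes\cO_X(jH)\\
 \text{is globally generated in codimension one}\end{array}\right\}.
\]
If $s\geq0$ and the twisted bundle $T_X\langle sH\rangle$ is nef, then
$\tau\leq s$.

\begin{theorem}\label{thm:main}
Set $\mathsf c(\alpha)\coloneqq\frac1{24}\max\{\tau^2-4\alpha^2,0\}$. For all
$(\alpha,B)\in\RR_{>0}\times\NS(X)_\RR$, every $\nu_{\alpha,B}$-semistable
object $E\in\Coh^{H,B}(X)$ satisfies
\begin{equation}\label{eq:quad}
 \alpha^2\Del_B(E)+4v_2^B(E)^2
 -6v_1^B(E)\Bigl(v_3^B(E)-\mathsf c(\alpha)\sqrt{\Del_B(E)}\Bigr)\geq0.
\end{equation}
\end{theorem}

When $\nu_{\alpha,B}(E)=0$, this inequality reads
\begin{equation}\label{eq:zero}
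 v_3^B(E)-\frac{\alpha^2}6v_1^B(E)\leq\mathsf c(\alpha)\sqrt{\Del_B(E)}.
\end{equation}
The theorem of \cite{LLPZ} is \eqref{eq:quad} with $\mathsf C$ in place of
$\mathsf c(\alpha)$. Since $T_X=\Omega_X^{n-1}\otimes\omega_X^{-1}$, we have
$\tau\leq(n-1)u+v$, so that $\mathsf c(\alpha)<\mathsf C/64$ for every
$\alpha$. The next result shows that neither the correction nor the threshold
$\tau/2$ can be lowered as a function of $\tau$, although a particular variety
may of course satisfy a better bound.

\begin{theorem}\label{thm:sharp}
For all integers $n\geq3$ and $m\geq1$ there is a smooth projective $n$-fold
$X$ with a very ample divisor $H$ such that $\tau(X,H)=m$, together with a
class $B$ and a sheaf $E$ with $\Del_B(E)=1$, for which the following holds.
The sheaf $E$ is $\nu_{\alpha,B}$-semistable of slope zero for all $\alpha>0$,
and \eqref{eq:zero} is an equality for all $\alpha\leq\tau/2$.
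\end{theorem}

\subsection{Applications}
By the original BMT inequality we mean \eqref{eq:quad} with
$\mathsf c(\alpha)$ replaced by $0$.

\begin{corollary}\label{cor:large}
The original BMT inequality holds for all $\alpha\geq\tau/2$ and all $B$. If
$mH$ is very ample and $vH-K_X$ is nef, it holds for all
$\alpha\geq(nm+v)/2$.
\end{corollary}

On a Calabi--Yau threefold with $mH$ very ample, the constant $96m^2$ of
\cite{LLPZ} thus becomes at most $\frac38m^2$, and it disappears for
$\alpha\geq\frac32m$.

\begin{corollary}\label{cor:nef}
Suppose that $T_X$ is nef, or is globally generated in codimension one. Then
the original BMT inequality holds for every polarization $H$, every
$\alpha>0$, and every $B$.
\end{corollary}

This covers all rational homogeneous varieties. Threefolds with nef tangent
bundle were treated by Koseki using their classification. He left open the case
of $\PP(T_{\PP^2})$ with arbitrary $H$ and $B$ \cite[Section 1.4]{Kos:nef},
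which Corollary~\ref{cor:nef} settles.

\subsection{Outline of the proof}
Wall-crossing reduces the theorem to the uncorrected inequality for an object
$E$ of slope zero with $\alpha>\tau/2$. Following \cite{LLPZ}, we reduce $E$
modulo $p$, filter its Frobenius pullback $M$, and apply a large volume
inequality to the factors. What is new is a sharp bound on the instability of
$M$. The model case is $E=\cO_D$ with $\cO_D(D)\equiv-\tau H|_D$. Here
$M=\cO_{pD}$ is unstable, with $p$ factors whose slopes are spaced $\tau$ apart.

We write $M$ as a two-term complex. Subobjects of $M$ in a tilted heart are
then sheaves $V$ through which the differential factors. In
Section~\ref{sec:proof} we show that, for enough values of the parameter, the
most destabilizing $V$ has an integrable connection with poles of bounded
degree. One can then enlarge or shrink $V$ along the polar divisor by
differentiating. Under these moves $\ch_2$ is convex up to a term controlled
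by $\tau$ (Section~\ref{sec:lattices}). In Section~\ref{sec:frobenius} we use
convexity to move $V$ until both the poles and the $p$-curvature vanish. At that
point $V$ descends by Cartier's theorem, and the semistability of $E$ applies.
The resulting bound is Theorem~\ref{thm:frob}, and its integral is exactly the
BMT inequality.

\begin{remark}
The pairing of Chern characters with polynomials that we use is in the spirit
of \cite{Li:real}, and the function $h$ of Section~\ref{sec:proof} is a variant
of the Chern degree function of Lahoz and Rojas \cite{LR}. Our moves are
modeled on the saturation of lattices in \cite{GL} and on the canonical
filtration of \cite{JRXY,Sun}. Bounding slope gaps by a second fundamental form
is the method of \cite{SB,Lan}. On curves, the comparison with oper polygons in
\cite{JP} is an antecedent of Theorem~\ref{thm:frob}. Rounding along directions
of convexity is known in optimization as pipage rounding \cite{AS}.
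\end{remark}

\subsection{Notation}
We write $U(j)=U\otimes\cO(jH)$. A property holds \emph{in codimension one} if
it holds at the generic point of every prime divisor. Given a twist $B$ and a
polynomial $f(x)$ of degree $\leq3$, we put
\[
 \pr Ef\coloneqq\frac1{H^n}\sum_{i=0}^3f^{(i)}(0)\,v_i^B(E).
\]
Thus $\pr{E(j)}{f(x)}=\pr E{f(x+j)}$ and
$\pr E{(x-y)^i/i!}=v_i^{B+yH}(E)/H^n$. We abbreviate
\[
 \deg_yE=\pr E{x-y},\qquad \deg=\deg_0,\qquad \mu=\deg/\rk,\qquad
 q_{s,u}=\tfrac12(x-s)(x-u).
\]
For a torsion sheaf $P$ of positive degree, $\hat\mu(P)=\pr P{x^2/2}/\deg P$.
The extremal Harder--Narasimhan (HN) slopes are $\mu^\pm$ and $\hat\mu^\pm$.
Let $\cT_y$ be the class of sheaves with $\mu^->y$, and $\cF_y$ that of
torsion-free sheaves with $\mu^+\leq y$. Then
$\Coh^y=\langle\cF_y[1],\cT_y\rangle$ is the heart $\Coh^{H,B+yH}$, and its
tilt-slope is
$\nu_{\rho,y}=\pr{\,\cdot\,}{q_{y-\rho,y+\rho}}/\deg_y$.

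\subsection{Related work}
For complex threefolds and $B\in B_0+\RR H$ with $B_0$ rational, the manuscript
\cite{OAI} obtains the original BMT inequality above some threshold depending
on $(X,H,B_0)$, by analytic methods. The threshold in
Corollary~\ref{cor:large} is explicit, optimal, independent of $B$, and valid in
all dimensions. Weaker inequalities for threefolds at large volume appear in
\cite{CF,Rek}.

We do not use the main theorem or the Frobenius estimates of \cite{LLPZ}, but we
do use their large volume inequality in characteristic $p$, recalled as
Theorem~\ref{thm:weak}. It is proved in \cite{LLPZ} for $n=3$ and quoted there
from \cite{LLSZ} for $n\geq4$. For $n\geq4$, Theorem~\ref{thm:main} therefore
relies on \cite{LLSZ} in the same way as \cite[Theorem 1.1]{LLPZ} does.

\section{Tilt-stability and reduction modulo \texorpdfstring{$p$}{p}}
\label{sec:setup}

\subsection{Reduction to the uncorrected inequality}
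Most of the paper is devoted to the following special case of
Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:core}
Assume that the ground field is algebraically closed, $B$ is rational, and
$\alpha>\tau/2$. Then every $\nu_{\alpha,B}$-semistable object $E$ of slope zero
satisfies $v_3^B(E)\leq\frac{\alpha^2}6v_1^B(E)$.
\end{theorem}

\begin{lemma}\label{lem:reduce}
Theorem~\ref{thm:core} implies Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
We may pass to the algebraic closure \cite[Lemma 9.21]{LM}. An object that is
$\nu_{\alpha,B}$-semistable of finite slope $\nu$ is semistable of slope zero at
$(\alpha',B')=(\sqrt{\alpha^2+\nu^2},B+\nu H)$ \cite[Lemma 2.8]{LLPZ}, and its
Chern character satisfies
\begin{equation}\label{eq:apex}
 \alpha^2\Del_B+4(v_2^B)^2-6v_1^Bv_3^B
 =-6v_1^B\Bigl(v_3^{B'}-\frac{\alpha'^2}6v_1^{B'}\Bigr).
\end{equation}
Since $\mathsf c$ is nonincreasing and $\Del_B\geq0$ on semistable objects, it
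suffices to prove \eqref{eq:zero}.

If \eqref{eq:zero} holds for rational $B$ and all $\alpha$ in an open interval,
then it holds for real $B$ on that interval. This is the argument of
\cite[Lemma 2.11]{LLPZ}: the stable factors $E_i$ of $E$ satisfy
$\sum\sqrt{\Del_B(E_i)}\leq\sqrt{\Del_B(E)}$, stability is open in $(\alpha,B)$,
and one passes from nearby rational parameters to slope zero as above. Hence
\eqref{eq:zero} holds for all $B$ when $\alpha>\tau/2$.

Now fix a rational $B_0$ and $A>\tau/2$. By \cite[Proposition 2.12]{LLPZ}, the
uncorrected inequality at $\alpha=A$ for all $B\in B_0+\RR H$ implies
\eqref{eq:zero} for these $B$ and all $\alpha>0$, with constant
$\frac16\max\{A^2-\alpha^2,0\}$. Let $A$ decrease to $\tau/2$, and pass to real
$B$ once more.
\end{proof}

\subsection{Setup}
From now until the end of Section~\ref{sec:proof}, we fix $B$, $\alpha$ and $E$
as in Theorem~\ref{thm:core}. As $\pr E{q_{-\alpha,\alpha}}=0$, there are real
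numbers $a,b,\mathsf d$ with
\begin{equation}\label{eq:class}
 \pr Ef=af(\alpha)-bf(-\alpha)+\mathsf d\,f'''(0).
\end{equation}
Taking $f=(x^3-\alpha^2x)/6$ shows that our goal is $\mathsf d\leq0$. Choose
integers $j,k,r$, with $r>0$ and
\begin{equation}\label{eq:jk}
 0\leq j/k<2\alpha,
\end{equation}
such that $(\Sym^kT_X)(j)$ is globally generated in codimension one and $T_X(r)$
is globally generated.

Choose a map $E^0\to E$ from a vector bundle that is surjective on $\cH^0$.
Then $E\simeq[E^{-1}\to E^0]$ for a torsion-free sheaf $E^{-1}$. If $P$ is a
sheaf supported in codimension $\geq2$, semistability gives $\Hom(P,E)=0$, and
so $\Ext^1(P,E^{-1})=0$. Hence $E^{-1}$ is reflexive.

Spread these data out over a finitely generated subring $S$ of the ground field.
For each large prime $p$, let $Y$ be a geometric fiber over a generic point of
$\operatorname{Spec}(S/p)$, and let $E_p$ be the complex on $Y$. Any dense open
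subset of $\operatorname{Spec}S$ contains all but finitely many of these points.
So $Y$ is smooth, $E_p^{-1}$ is reflexive, and the global generation properties
above hold on $Y$. Let $F$ be the absolute Frobenius of $Y$ and put
\[
 M=[M^{-1}\xrightarrow{\ d\ }M^0]\coloneqq F^*E_p,\qquad t\coloneqq p\alpha.
\]
The sheaves $M^i$ are reflexive and carry canonical connections of
$p$-curvature zero, for which $d$ is horizontal. \emph{On $Y$ we use the twist
$pB$}, unless we say otherwise. Thus $\pr M{f(x)}=\pr E{f(px)}$.

We fix a nonprincipal ultrafilter on the set of primes. An object on $Y$ is
always a sequence of objects indexed by $p$. Assertions, limits, and the symbols
$O(\cdot)$ and $o(\cdot)$ are understood along the ultrafilter; in particular, a
bounded integer may be treated as a constant. The constants in $O(\cdot)$ may
depend on the sequences involved. By contrast, the letter $K$ denotes positive
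constants that depend only on the data fixed so far.

\subsection{Inequalities in characteristic \texorpdfstring{$p$}{p}}
We use the following known results.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} There is $\epsilon_0\geq0$, independent of $p$, such that
$H^{n-2}.(\ch_1^2-2\ch_0\ch_2)\geq-\epsilon_0H^n\ch_0^2$ for all
slope-semistable torsion-free sheaves on $Y$
(\cite{Lan,Kos:BG}; see \cite[Theorem 2.6]{LLPZ}).
\item\label{F2} For torsion-free sheaves $U,U'$ of bounded rank, the untwisted
slopes satisfy $\mu^\pm(F^*U)=p\mu^\pm(U)+O(1)$ and
$\mu^+(\cH om(U,U'))\leq\mu^+(U')-\mu^-(U)+O(1)$
\cite[Corollary 2.5, Theorems 2.7 and 6.1]{Lan}.
\item\label{F3} For $\rho^2>\epsilon_0$, HN filtrations for $\nu_{\rho,y}$
exist. Let $N$ be semistable of finite slope $\nu$, and put
$w=\sqrt{\rho^2+\nu^2-\epsilon_0}$. Then $N$ is semistable of slope zero at
$(\sqrt{\rho^2+\nu^2},y+\nu)$, it satisfies $\Del+\epsilon_0v_0^2\geq0$, and
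\[
 \mu^+(\cH^{-1}N)\leq y+\nu-w,\qquad \mu^-(\cH^0N)\geq y+\nu+w
\]
\cite[Proposition 2.7, Lemmas 2.8 and 2.10]{LLPZ}.
\end{enumerate}
The last inequalities hold on $X$ with $\epsilon_0=0$. Applying them to $E$,
spreading out, and using \ref{F2}, we get
\begin{equation}\label{eq:gapM}
 \mu^+(\ker d)\leq-t+O(1),\qquad \mu^-(\cok d)\geq t-O(1).
\end{equation}

\begin{theorem}[{\cite[Proposition 3.8 and Lemma 5.2]{LLPZ}}]\label{thm:weak}
For a suitable choice of $S$, there are a number $\rho_0$ and a rational cycle
class $\Gamma$ of codimension two on the model of $X$ with the following
property. Put $\gamma_y(N)=H^{n-3}.\Gamma.\ch_1^{pB+yH}(N)/H^n$. If
$\rho\geq\rho_0$, $y\in\QQ$, and $N$ is a $\nu_{\rho,y}$-semistable object of
slope zero on $Y$, then
\[
 \pr N{(x-y)^3/6}\leq\tfrac{\rho^2}6\deg_yN+\gamma_y(N).
\]
\end{theorem}

Write $g=H^{n-2}.\Gamma/H^n$, and increase $\rho_0$ so that
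$\rho_0^2>\max\{\epsilon_0,3|g|\}$.

\begin{corollary}\label{cor:weak}
If $\rho\geq\rho_0$, $\rho^2,y\in\QQ$, and $N$ is $\nu_{\rho,y}$-semistable of
finite slope $\nu$, then
$\pr N{(x-y)^3/6}\leq(\rho^2+\nu^2)\deg_yN+\gamma_y(N)$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:weak} at $(\sqrt{\rho^2+\nu^2},y+\nu)$ expands to
\[
 \pr N{(x-y)^3/6}\leq\tfrac{\rho^2+4\nu^2}6\deg_yN
 +\bigl(\tfrac{\rho^2}3-g\bigr)\nu\rk N+\gamma_y(N).
\]
The discriminant inequality in \ref{F3} gives $\nu\rk N\leq\frac12\deg_yN$.
\end{proof}

For divisor classes on $Y$, put $(D,D')=H^{n-2}.D.D'/H^n$ and $\deg D=(D,H)$. By
the Hodge index theorem, $\|D\|^2=2(\deg D)^2-(D,D)$ defines a seminorm, with
$|\deg D|\leq\|D\|$ and $|(D,D')|\leq\|D\|\|D'\|$. For a slope-semistable
torsion-free sheaf $U$, \ref{F1} says that
\begin{equation}\label{eq:BG}
 \pr U{x^2}\leq\rk U\,\bigl(2\mu(U)^2+\epsilon_0\bigr)
 -\|\ch_1^{pB}(U)\|^2/\rk U.
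\end{equation}

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item If $U$ is torsion-free and slope-semistable, then
$\pr U{q_{s,u}}\leq\rk U\,\bigl(q_{s,u}(\mu(U))+\epsilon_0/2\bigr)$.
\item If $U$ is torsion-free of bounded rank with $\mu^\pm(U)=O(p)$, then
$\pr U{x^2}\leq O(p^2)$. If also $\pr U{x^2}\geq-O(p^2)$, then
$\|c_1(U)\|=O(p)$.
\item Every effective divisor $D$ satisfies $\|D\|\leq K\deg D$.
\item Let $P$ be a torsion sheaf of positive degree. If $P$ is a quotient of
$M^{-1}$ or $M^0$, then $\hat\mu(P)\geq-K(p+\deg P)$. If $P=V/M^{-1}$ with $V$
torsion-free, then $\hat\mu(P)\leq K(p+\deg P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \eqref{eq:BG}, applied to HN factors. For a prime
divisor $D$, the map $T_Y\to\cO_D(D)$ is nonzero, so $\cO_D(D+rH)$ has a nonzero
section. Thus $(D,D)\geq-r\deg D$. As $\deg D\geq1/H^n$, part (c) follows for
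prime divisors, and then in general by the triangle inequality.

There is an integer $e$, independent of $p$, such that $M^{-1}$, $M^0$ and
$(M^{-1})^\vee$ are quotients of sums of copies of $\cO(-pe)$. A torsion
quotient of such a sum is filtered by sheaves $\cO_W(-pe)$, for subschemes
$W\subsetneq Y$. If $D$ is the divisorial part of $W$, then
\[
 \pr{\cO_W(-pe)}{x^2}\geq-(D,D+2peH+2pB)\geq-K(p+\deg D)\deg D.
\]
This proves the first half of (d). For the second, apply the same estimate to
$(M^{-1})^\vee/V^\vee$ with the twist $-pB$, and use
$\pr V{x^2}\leq\pr{V^{\vee\vee}}{x^2}$.
\end{proof}

\subsection{Factorizations}

\begin{definition}
A \emph{factorization} of $M$ is a coherent sheaf $V$ with maps
$M^{-1}\xrightarrow{\iota}V\xrightarrow{\pi}M^0$ such that $\pi\iota=d$. We write
\[
 \ker V=\ker\pi,\qquad \cok V=\cok\iota,\qquad
 [V,f]=\pr Vf-\pr{M^{-1}}f.
\]
We call $V$ \emph{$y$-admissible} if $\ker V\in\cF_y$ and $\cok V\in\cT_y$. The
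same terms apply to $E$ and $E_p$.
\end{definition}

\begin{lemma}\label{lem:fact}
Suppose that $M\in\Coh^y$. A $y$-admissible factorization $V$ gives an exact
sequence $0\to G\to M\to Q\to0$ in $\Coh^y$ with $G=[M^{-1}\to V]$ and
$Q=[V\to M^0]$, so that $\pr Gf=[V,f]$. Every subobject arises in this way. The
sheaf $V$ is torsion-free, and it is reflexive if $\Hom(P,Q)=0$ for all sheaves
$P$ supported in codimension $\geq2$.
\end{lemma}

\begin{proof}
The octahedral axiom gives a triangle $G\to M\to Q$. Both $G$ and $Q$ lie in
$\Coh^y$, since $\cH^{-1}G\subset\ker d$ and $\cH^0Q$ is a quotient of $\cok d$.
Conversely, given $G$ and $Q$, let $V[1]$ be the cone of $M^0\to M\to Q$. This
map is surjective on $\cH^0$, so $V$ is a sheaf, and the octahedral axiom
provides $\iota$. The sheaf $V$ is torsion-free because $\ker V$ and $M^0$ are.
The last hypothesis gives $\Ext^1(V^{\vee\vee}/V,V)=0$, so $V=V^{\vee\vee}$.
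\end{proof}

The semistability of $E$ passes to characteristic $p$ in the following form.

\begin{lemma}\label{lem:special}
Let $W$ be a reflexive factorization of $E_p$ of bounded rank, and use the twist
$B$. If $\mu^+(\ker W)\leq-\alpha$ and $\mu^-(\cok W)\geq\alpha$, then
$[W,q_{-\alpha,\alpha}]\leq0$.
\end{lemma}

\begin{proof}
Consider all such factorizations of a given rank with
$[W,q_{-\alpha,\alpha}]>0$. We have
$\mu^+(W)\leq\max\{-\alpha,\mu^+(E_p^0)\}$ and
$\mu^-(W)\geq\min\{\alpha,\mu^-(E_p^{-1})\}$, and so $\pr W{x^2}$ is bounded
below. By \eqref{eq:BG} with the twist $B$, $\|c_1(W)\|$ is bounded. Hence the
second coefficient of the Hilbert polynomial of $W$ is bounded and the third is
bounded below. Reflexive sheaves with these properties and bounded $\mu^+$ form
a bounded family over $S$ \cite[Theorem 4.4]{Lan}.

The triples $(W,\iota,\pi)$ therefore occur in a family of finite type over $S$.
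On this family, the three inequalities imposed on $W$ define a constructible
set. If $W$ exists for infinitely many $p$, the image of this set in
$\operatorname{Spec}S$ is dense, so it contains the generic point. We obtain a
$0$-admissible factorization of $E$, and thus a subobject $G\subset E$ with
$\pr G{q_{-\alpha,\alpha}}>0$. This contradicts the semistability of $E$.
\end{proof}

\section{Lattices in rational connections}\label{sec:lattices}

In this section and the next, we fix a reduced divisor $Z\subset Y$ of bounded
degree and a nonzero section $\partial$ of $T_Y(r)$. They will be chosen in
Section~\ref{sec:proof}.

For a nonzero section $\xi$ of $T_Y(r)$, let $\cD_\xi$ be the bimodule of
differential operators of order $\leq1$ whose symbol lies in
$\xi\cdot\cO(-r)\subset T_Y$. The functor $U\mapsto\cD_\xi U=\cD_\xi\otimes U$
is exact, and there is a natural sequence
\begin{equation}\label{eq:jet}
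 0\to U\to\cD_\xi U\to U(-r)\to0.
\end{equation}
A connection on $U$ along $\xi$ is the same thing as a retraction
$\cD_\xi U\to U$.

\subsection{Tame lattices}

\begin{definition}
A \emph{lattice} is a reflexive factorization $V$ of $M$, together with an
integrable connection $\nabla$ on its generic fiber $\VV$, such that $\iota$ and
$\pi$ are horizontal and $\nabla$ is regular on $V$ outside $Z$. It is
\emph{invariant} if $\nabla$ is regular on $V$ everywhere.
\end{definition}

A subsheaf or quotient of $V$ is called \emph{horizontal} if its generic fiber
is. A lattice is determined by its stalks in codimension one, and we define all
operations on these stalks. If $\VV'\subset\VV$ is horizontal and contains
$\im\iota$, then $V\cap\VV'$ is a lattice, called a \emph{restriction} of $V$.
If $\VV''\subset\VV$ is horizontal and is killed by $\pi$, then the image of $V$
in $\VV/\VV''$ defines a lattice, called a \emph{projection} of $V$.

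We also write $\partial$ for the covariant derivative along a local generator of
$\partial\cdot\cO(-r)$. The formulas
\[
 V_+=V+\partial V,\qquad V_-=\{v\in V\mid\partial v\in V\}
\]
define lattices $V_-\subset V\subset V_+$ that agree outside $Z$. For $i\geq0$,
let $V_i$ and $V_{-i}$ be the $i$-fold iterates. Projections commute with
$V\mapsto V_+$, and restrictions commute with $V\mapsto V_-$. Put
\[
 \ell(V)\coloneqq\deg(V_+/V)\in\tfrac1{H^n}\ZZ_{\geq0}.
\]
We say that $V$ is \emph{upper-tame} if $\nabla_\xi V\subset V_+$ for all local
vector fields $\xi$, \emph{lower-tame} if $\nabla_\xi V_-\subset V$ for all such
$\xi$, and \emph{tame} if both hold.

The dual $V^\vee$ is a lattice for $[(M^0)^\vee\to(M^{-1})^\vee]$, for which we
use the twist $-pB$. Duality exchanges $V_+$ with $V_-$, upper-tame with
lower-tame, and projections with restrictions. It preserves $\ell$, and
$\pr{V^\vee}{f(-x)}=\pr Vf$ for $\deg f\leq2$. Each statement of this section
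thus has a dual statement, which we use freely.

\begin{lemma}\label{lem:tame}
Let $V$ be a lattice.
\begin{enumerate}
\item We have $\deg(V/V_-)=\ell(V)$ and $\ell(V_+)\leq\ell(V)$. If equality
holds, then $(V_+)_-=V$. Projections do not increase $\ell$.
\item If $V$ is upper-tame, so are $V_+$ and all projections of $V$. If moreover
$\ell(V_+)=\ell(V)$, then $V_+$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
In codimension one, $\partial$ induces an $\cO$-linear isomorphism
$V/V_-\to V_+/V$. Apply this to $V_+$ and use $V\subset(V_+)_-$ to get the
assertions on $V_+$ in (a). If $V$ is upper-tame, integrability gives
$\nabla_\xi\partial V\subset\partial\nabla_\xi V+\nabla_{[\xi,\partial]}V
\subset V_2$, so $V_+$ is upper-tame. It is lower-tame if $(V_+)_-=V$. The
assertions on projections are immediate.
\end{proof}

\subsection{Growth conditions}

\begin{definition}
A reflexive sheaf $V$ is \emph{moderate} if
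\[
 \rk V=O(1),\quad \mu^\pm(V)=O(p),\quad \hat\mu^\pm(V|_Z)=O(p),\quad
 \pr V{x^2}=O(p^2).
\]
For a lattice we also require $\ell(V)=O(1)$.
\end{definition}

This notion is self-dual, since $V^\vee|_Z=\mathcal Ext^1(V|_Z,\cO(-Z))$ outside
codimension three, and since twisting by $\cO(Z)$ changes $\hat\mu$ by $O(1)$ by
Lemma~\ref{lem:basic}(c). A moderate sheaf has $\|c_1\|=O(p)$ by
Lemma~\ref{lem:basic}(b). In the other direction, we have the following
observation.
\begin{itemize}
\item[$(*)$] If $V$ has bounded rank and $\|c_1(V)\|=O(p)$, then $\deg V$ and
$\pr{V|_Z}{x^2}$ are $O(p)$. Lower bounds $-O(p)$ for $\mu^-(V)$ and
$\hat\mu^-(V|_Z)$ then imply upper bounds $O(p)$ for $\mu^+(V)$ and
$\hat\mu^+(V|_Z)$.
\end{itemize}

\begin{lemma}\label{lem:moderate}
\leavevmode
\begin{enumerate}
\item Let $V\subset V'$ be reflexive sheaves that agree outside $Z$, with
$\deg(V'/V)=O(1)$. If $\hat\mu^\pm(V|_Z)$ and $\hat\mu^\pm(V'|_Z)$ are $O(p)$,
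then $\pr{V'/V}{x^2}=O(p)$.
\item If $V$ is a moderate lattice and $i=O(p)$, then $V_i$ is moderate.
\item If $V$ is moderate and $N\subset V$ is saturated with $\deg N=O(p)$, then
$(V/N)^{\vee\vee}$ is moderate.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For some $c=O(1)$, the sheaf $V'/V$ is both a subsheaf of $V(cZ)/V$ and a
quotient of $V'/V'(-cZ)$. These are filtered by bounded twists of $V|_Z$ and of
$V'|_Z$.

(b) By duality we may take $i\geq0$. As $\deg(V_i/V)\leq i\ell(V)$, we have
$\|c_1(V_i)\|=O(p)$, and clearly $\mu^-(V_i)\geq\mu^-(V)$. The map
$\cD_\partial V\to V_+$ is surjective in codimension one. So \eqref{eq:jet} and
induction give $\hat\mu^-(V_i|_Z)\geq\hat\mu^-(V|_Z)-ir$. Now use $(*)$, and
apply (a) to each of the $i$ steps; the bounds are uniform.

(c) Both $N$ and $V/N$ have $\mu^\pm=O(p)$. Lemma~\ref{lem:basic}(b) and
additivity show that $V'=(V/N)^{\vee\vee}$ has $\pr{V'}{x^2}=O(p^2)$ and
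$\|c_1(V')\|=O(p)$. Since $V\to V'$ is surjective in codimension one,
$\hat\mu^-(V'|_Z)\geq\hat\mu^-(V|_Z)$, and $(*)$ applies.
\end{proof}

A horizontal subquotient of $V$ has an HN filtration with respect to horizontal
subsheaves. We call its slopes the \emph{horizontal slopes}.

\begin{lemma}\label{lem:horizontal}
Let $V$ be an upper-tame or lower-tame lattice with $\rk V$ and $\ell(V)$
bounded. If a torsion-free horizontal subquotient $N$ of $V$ is semistable with
respect to horizontal subsheaves, then $\mu^+(N)-\mu^-(N)=O(1)$.
\end{lemma}

\begin{proof}
For some $c=O(1)$ we have $V(-cZ)\subset V_-\subset V_+\subset V(cZ)$. Either
tameness condition gives $\nabla V\subset V\otimes\Omega_Y(cZ)$, and $N$
inherits this bound. A proper step $N'$ of the usual HN filtration of $N$ is not
horizontal, so its second fundamental form
$N'\to(N/N')\otimes\Omega_Y(cZ)$ is nonzero. As $\Omega_Y$ embeds in a sum of
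copies of $\cO(r)$, consecutive HN slopes differ by at most $r+c\deg Z$.
\end{proof}

\subsection{Normalization and strings}
Let $s\leq u$ be of size $O(p)$. A lattice $V$ is \emph{$(s,u)$-normal} if all
horizontal slopes of $\ker V$ are $\leq s$ and all horizontal slopes of $\cok V$
are $\geq u$. The first condition passes to smaller lattices. The second passes
to larger lattices in $\VV$ and to projections. We call $V$
\emph{$(s,u)$-good} if it is moderate, tame and $(s,u)$-normal.

Let $\mathsf nV$ be the projection of $V$ along the part of $\ker V$ with
horizontal slopes $>s$. Put $V^{(0)}=\mathsf nV$ and
$V^{(i+1)}=\mathsf n\bigl((V^{(i)})_+\bigr)$. Neither the rank nor $\ell$
increases along this sequence. The \emph{complexity} of a lattice is the integer
$\rk V+H^n\ell(V)$.

\begin{lemma}\label{lem:normalize}
Let $V$ be moderate, upper-tame and $(s',u)$-normal, where $s\leq s'\leq u$.
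There is a bounded $e\geq1$ such that $\overline V\coloneqq V^{(e)}$ is
$(s,u)$-good. It has the form $U_e$ for a projection $U$ of $V$. If
$y_1\leq s\leq s'\leq y_2$ and $y_1,y_2=O(p)$, then
\[
 [\overline V,q_{y_1,y_2}]\geq[V,q_{y_1,y_2}]-O(p).
\]
\end{lemma}

\begin{proof}
Every $V^{(i)}$ is upper-tame and $(s,u)$-normal. Let $e\geq1$ be the first index
at which the complexity does not drop. Then $V^{(e)}=(V^{(e-1)})_+$ is tame by
Lemma~\ref{lem:tame}. By Lemma~\ref{lem:horizontal}, each subsheaf $N$ removed by
$\mathsf n$ has all its slopes in $[s-O(1),s'+O(1)]$. Therefore
$\pr N{q_{y_1,y_2}}\leq O(p)$ by Lemma~\ref{lem:basic}(a). Taking reflexive hulls
does not decrease $[\,\cdot\,,q_{y_1,y_2}]$. By Lemma~\ref{lem:moderate}, all
the lattices involved are moderate, and each step
$V^{(i)}\mapsto(V^{(i)})_+$ changes this quantity by $O(p)$.
\end{proof}

Let $V$ be $(s,u)$-good. Its \emph{string} $I(V)$ is the largest interval of
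integers containing $0$ on which $V_i$ is $(s,u)$-normal and
$\ell(V_i)=\ell(V)$. By Lemma~\ref{lem:tame} and its dual, $V_i$ is tame for
$i\in I(V)$, and $(V_i)_\pm=V_{i\pm1}$ whenever both indices lie in $I(V)$. If
$1\notin I(V)$, the lattice $\overline V$ of Lemma~\ref{lem:normalize} has
strictly smaller complexity than $V$. The dual statement holds if
$-1\notin I(V)$.

The next lemma is the source of the sharp constant.

\begin{lemma}\label{lem:convex}
Let $V$ be $(s,u)$-good, let $J\subset I(V)$ be an interval with endpoints
$O(p)$, and let $y_1,y_2,c=O(p)$. Up to $O(p)$, the function
\[
 f(i)=[V_i,q_{y_1,y_2}]+\alpha\,\ell(V)\,i^2+ci
\]
attains its maximum on $J$ at an endpoint.
\end{lemma}

\begin{proof}
Write $q=q_{y_1,y_2}$, $\ell=\ell(V)$ and $P_i=V_{i+1}/V_i$, with all indices in
$J$. Each $P_i$ has degree $\ell$, and is pure or zero because $V_i$ is
reflexive. By tameness, $\nabla$ induces $\cO$-linear maps
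$T_Y\otimes P_i\to P_{i+1}$. By integrability, these compose to maps
\[
 \Sym^kT_Y\otimes P_i\to P_{i+k}.
\]
At a generic point $z$ of $Z$, the element $\partial^k$ acts surjectively. By
Nakayama's lemma, surjectivity is an open condition on the fiber of $\Sym^kT_Y$
at $z$. Since $(\Sym^kT_Y)(j)$ is globally generated at each such $z$, a general
section gives a map $P_i(-j)\to P_{i+k}$ that is surjective in codimension one.
The degrees agree and $P_i$ is pure, so this map is injective, with cokernel
supported in codimension $\geq2$. Hence
\[
 \pr{P_{i+k}}q\geq\pr{P_i}q-j\ell.
\]
The increments $f'(i)=f(i+1)-f(i)$ thus satisfy
$f'(i+k)-f'(i)\geq(2\alpha k-j)\ell\geq0$, by \eqref{eq:jk}. So $f$ is convex on
each residue class modulo $k$, and attains its maximum within $k$ steps of an
endpoint. Finally, $f'(i)=O(p)$ by Lemma~\ref{lem:moderate}.
\end{proof}

\section{Frobenius estimates}\label{sec:frobenius}

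The aim of this section is the following bound, where $a$ is defined by
\eqref{eq:class}.

\begin{theorem}\label{thm:frob}
Let $\beta\in[-\alpha,\alpha]$, and let $V$ be a moderate, upper-tame,
$(p\beta,p\beta)$-normal lattice. Then
\[
 [V,q_{p\beta,p\beta}]\leq\frac a2(\alpha-\beta)^2p^2+o(p^2).
\]
\end{theorem}

We first bound $[V,q_{-t,t}]$ for $(-t,t)$-normal lattices, and then interpolate.

\subsection{Vanishing of the \texorpdfstring{$p$}{p}-curvature}

\begin{lemma}\label{lem:descent}
Let $U$ be a lower-tame lattice with $\rk U$ and $\ell(U)$ bounded, and assume
that the horizontal slopes of $\ker U$ are $\leq-t$.
\begin{enumerate}
\item There is an invariant lattice $W\subset U$, possibly of smaller rank, such
that $\deg_t(U/W)\leq p\,\ell(U)$.
\item If $U$ is $(-t,t)$-normal and $\ell(U)=0$, then $[U,q_{-t,t}]\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the kernel of the map from $U_{-p}$ onto the part of $\cok(U_{-p})$
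with horizontal slopes $<t$. Then
$\deg_t(U/W)\leq\deg(U/U_{-p})\leq p\ell(U)$. We have $W=U'_{-p}$ for a
restriction $U'$ of $U$, and all the lattices $U'_{-i}$ are lower-tame. So the
$p$-curvature $\psi(\xi)=\nabla_\xi^p-\nabla_{\xi^{[p]}}$ maps $W$ to $U'$. It
satisfies $\psi\iota=0$ and $\pi\psi=0$, and therefore defines a map
\[
 F^*T_Y\to\cH om(\cok W,\ker U').
\]
We compare untwisted slopes. By Lemma~\ref{lem:horizontal} and \ref{F2}, the
target has $\mu^+\leq-2p\alpha+O(1)$. Since $(\Sym^kT_Y)(j)$ is generically
generated, $\mu^-(T_Y)\geq-j/k$, and so the source has $\mu^-\geq-pj/k-O(1)$. By
\eqref{eq:jk}, $\psi$ vanishes on $W$, and hence on $U'$.

If $v\in U'_{-(p-1)}\subset U'_{-1}$, then
$\partial^pv=\nabla_{\partial^{[p]}}v\in U'$ by lower-tameness. Thus
$U'_{-(p-1)}=U'_{-p}$, and $W_-=W$. As $W$ is lower-tame, it is invariant. This
proves (a).

In (b) we have $W=U$, so $U$ is invariant with $p$-curvature zero. By Cartier's
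theorem \cite[Theorem 5.1]{Katz}, $U$ is the Frobenius pullback of a
factorization of $E_p$. The latter is reflexive because $F$ is faithfully flat,
and it satisfies the slope conditions of Lemma~\ref{lem:special} because $U$ is
$(-t,t)$-normal. That lemma gives (b).
\end{proof}

\subsection{Bounding instability by poles}

\begin{proposition}\label{prop:poles}
If $V$ is $(-t,t)$-good, then
$[V,q_{-t,t}]\leq\frac14\alpha p^2\ell(V)+O(p)$.
\end{proposition}

\begin{proof}
In this proof, normality and strings refer to $(-t,t)$, and $q=q_{-t,t}$. For a
normal lattice $V$, define
\[
 R^-(V)=\min_W\ \deg_t(V/W),\qquad
 R^+(V)=\min_{W'}\ (\deg_{-t}W'-\deg_{-t}V).
\]
Here $W$ runs over the invariant lattices contained in a restriction of $V$, and
$W'$ over the invariant lattices containing a projection of $V$, in each case
with torsion quotient. Duality exchanges $R^-$ and $R^+$. If $V$ is good,
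normality, Lemma~\ref{lem:descent}(a) and its dual give
$0\leq R^\pm(V)\leq p\ell(V)$. The competing lattices $W$ and $W'$ do not change
along a string, so
\begin{equation}\label{eq:R}
 R^\pm(V_i)=R^\pm(V)\mp i\,\ell(V)\qquad(i\in I(V)).
\end{equation}
In particular, $I(V)\subset[-p,p]$ if $\ell(V)>0$. Put
\[
 f_V(i)=[V_i,q]-\alpha\Bigl(i\bigl(R^+(V_i)-R^-(V_i)\bigr)
 +\bigl(i^2+\tfrac{p^2}4\bigr)\ell(V)\Bigr).
\]
We prove by induction on the complexity that $f_V(i)\leq O(p)$ for every good
$V$ and every $i\in I(V)$. The case $i=0$ is the proposition.

If $\ell(V)=0$, the claim is Lemma~\ref{lem:descent}(b). Otherwise \eqref{eq:R}
shows that $f_V$ has the form required in Lemma~\ref{lem:convex}, up to an
additive term independent of $i$. So it suffices to treat the endpoints of
$I(V)$. The two cases are dual, and we take $i=\max I(V)\geq0$. Apply
Lemma~\ref{lem:normalize} to $V'=V_i$. We obtain a good lattice $\overline V$ of
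smaller complexity with $[\overline V,q]\geq[V',q]-O(p)$, and
$\overline V=U_{i+e}$ for a projection $U$ of $V$. Set
$\delta=\ell(V)-\ell(\overline V)\geq0$.

\medskip\noindent\textbf{Step 1.} \emph{We have $-i\in I(\overline V)$.}

For $0\leq m\leq i$, we have $\overline V_{-m}\supset U_{i+e-m}$, and hence
$(\overline V_{-m})_m=\overline V$. Neither operation increases $\ell$, so
$\ell(\overline V_{-m})=\ell(\overline V)$. The lattice $\overline V_{-m}$ is
normal because it lies between $U$ and $\overline V$.

\medskip\noindent\textbf{Step 2.} \emph{We have $R^+(\overline V)\leq R^+(V')$.}

It is enough to show that $R^+(\mathsf n(L_+))\leq R^+(L)$ for a normal lattice
$L$. Let $N\subset L_+$ be the subsheaf removed by $\mathsf n$, and let $W'$
compute $R^+(L)$. Being invariant, $W'$ contains the image of $L_+$. Let $W''$ be
its projection along the image of $N$. Then $W''$ is invariant and contains a
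projection of $\mathsf n(L_+)$. The horizontal slopes of $N$ are $>-t$, so
$\deg_{-t}W''\leq\deg_{-t}W'$. On the other hand, the normality of $L$ gives
$\deg_{-t}\mathsf n(L_+)\geq\deg_{-t}(L/(L\cap N))\geq\deg_{-t}L$.

\medskip\noindent\textbf{Step 3.}
\emph{We have $R^-(V')\leq R^-(\overline V)+p\delta$.}

Let $\overline W\subset\overline V$ compute $R^-(\overline V)$, and let
$L\subset V'$ be its preimage under the natural map $v\mapsto\bar v$ from $V'$
to $\overline V$. Since $\overline W$ is invariant, $L$ is a lower-tame lattice
with $L_-=L\cap V'_-$. In codimension one, $v\mapsto\partial^{e+1}\bar v$ defines
an $\cO$-linear surjection $V'/V'_-\to\overline V_+/\overline V$ that kills
$L/L_-$. Thus $\ell(L)\leq\delta$. The map $V'/L\to\overline V/\overline W$ is
injective with torsion cokernel, so $\deg_t(V'/L)\leq R^-(\overline V)$. Now
apply Lemma~\ref{lem:descent}(a) to $L$.

\medskip\noindent\textbf{Step 4.}
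By Step 1, $V^*=\overline V_{-i}$ is good, $i\in I(V^*)$, and
$V^*_i=\overline V$. Steps 2 and 3 give
\[
 f_{V^*}(i)\geq f_V(i)-\alpha ip\delta
 +\alpha\bigl(i^2+\tfrac{p^2}4\bigr)\delta-O(p)
 =f_V(i)+\alpha\delta\bigl(i-\tfrac p2\bigr)^2-O(p).
\]
By induction $f_{V^*}(i)\leq O(p)$, and so $f_V(i)\leq O(p)$.
\end{proof}

\subsection{Interpolation}
Fix an integer $R$. For $\beta,\eta\in\RR$, define
\[
 \cK(\beta,\eta)\coloneqq\sup_V\ \lim_p
 \left(\frac{[V,q_{p\beta,p\eta}]}{p^2}
 -\frac{(\beta-\eta)^2}{16\alpha}\,\ell(V)\right),
\]
where $V$ runs over the $(p\eta,p\eta)$-good lattices of rank $\leq R$.

\begin{lemma}\label{lem:K}
The function $\cK$ is symmetric, it is convex in each variable separately, and
$\cK(-\alpha,\alpha)\leq0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:normalize} or its dual, the supremum is unchanged if we
restrict it to $(p\min\{\beta,\eta\},p\max\{\beta,\eta\})$-good lattices. This
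proves the symmetry. With Proposition~\ref{prop:poles}, it also gives
$\cK(-\alpha,\alpha)\leq0$.

Fix $\eta$ and $\beta_-<\beta_+$, and let $\lambda$ be an affine function with
$\cK(\beta_\pm,\eta)\leq\lambda(\beta_\pm)$. Put
\[
 \phi(V,\beta)=[V,q_{p\beta,p\eta}]
 -\frac{p^2(\beta-\eta)^2}{16\alpha}\ell(V)-p^2\lambda(\beta).
\]
We claim that $\phi(V,\beta)\leq o(p^2)$ for every $(p\eta,p\eta)$-good $V$ of
rank $\leq R$ and every $\beta\in[\beta_-,\beta_+]$, where $\beta$ may depend on
$p$. This gives the convexity.

We use induction on the complexity. Let $\beta_i=\beta-4\alpha i/p$, and let $J$
be the set of $i\in I(V)$ with $\beta_i\in[\beta_-,\beta_+]$. For $i\in J$,
\[
 q_{p\beta_i,p\eta}=q_{p\beta,p\eta}+2\alpha i(x-p\eta),\qquad
 [V_i,x-p\eta]=[V,x-p\eta]+i\ell(V).
\]
It follows that
\[
 \phi(V_i,\beta_i)=[V_i,q_{p\beta,p\eta}]+\alpha\ell(V)i^2+ci+c',
\]
where $c=O(p)$ and $c'$ do not depend on $i$. By Lemma~\ref{lem:convex}, we need
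only bound this at an endpoint $i$ of $J$. If $\beta_i=\beta_\pm+O(1/p)$, the
choice of $\lambda$ does so. Otherwise $i$ is an endpoint of $I(V)$. Then
Lemma~\ref{lem:normalize}, or its dual, gives a good lattice $\overline V$ of
smaller complexity with
$\phi(\overline V,\beta_i)\geq\phi(V_i,\beta_i)-O(p)$, and induction applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frob}]
By Lemma~\ref{lem:normalize}, it suffices to show that
$\cK(\beta,\beta)\leq\frac a2(\alpha-\beta)^2$ for every $R$.

Let $V$ be $(t,t)$-good of rank $\leq R$. We have
$\mu^+(V)\leq\max\{\mu^+(\ker V),\mu^+(M^0)\}$ and
$\mu^-(V)\geq\min\{\mu^-(\cok V),\mu^-(M^{-1})\}$. So $|\mu^\pm(V)|\leq Kp$, and
Lemma~\ref{lem:basic}(a) gives $[V,q_{t,t}]\leq K(R+1)p^2$. By normality and
\eqref{eq:gapM},
\[
 [V,x-t]=\deg_t\cok V-\deg_t\ker\iota\geq0.
\]
Since $q_{p\eta,t}=q_{t,t}-\frac12(p\eta-t)(x-t)$, the function
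$\cK(\eta,\alpha)$ is bounded above for $\eta\geq\alpha$. It is convex and
$\cK(-\alpha,\alpha)\leq0$. Hence $\cK(\eta,\alpha)\leq0$ for all
$\eta\geq-\alpha$.

If instead $V$ is $(-t,-t)$-good, then
\[
 [V,x+t]-\pr M{x+t}=\deg_{-t}\ker V-\deg_{-t}\cok\pi\leq0.
\]
In the same way, the convex function
$\cK(\eta,-\alpha)-\pr E{q_{\eta,-\alpha}}$ is bounded above for
$\eta\leq-\alpha$. It is nonpositive at $\eta=\alpha$, and therefore for all
$\eta\leq\alpha$. By symmetry and \eqref{eq:class}, we have shown that
\[
 \cK(\alpha,\beta)\leq0,\qquad \cK(-\alpha,\beta)\leq a\alpha(\alpha-\beta).
\]
Convexity in the first variable now gives
$\cK(\beta,\beta)\leq\frac{\alpha-\beta}{2\alpha}\cdot a\alpha(\alpha-\beta)$,
as required.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix a small rational number $\varepsilon>0$, and put $\rho=\varepsilon p$ and
$\sq_y=q_{y-\rho,y+\rho}$. The constants $K$ do not depend on $\varepsilon$,
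while those in $O(\cdot)$ may.

\subsection{The destabilizing subobjects}
Let $|y|\leq t-\rho/2$. By \eqref{eq:gapM} we have $M\in\Coh^y$, and a subobject
of $M$ with $\deg_y=0$ is a sheaf supported in codimension $\geq2$. Such a
subobject is zero because $M^{-1}$ is reflexive. So all HN slopes of $M$ for
$\nu_{\rho,y}$ are finite. Let $G_y\subset M$ be the part with positive slopes,
let $Q_y=M/G_y$, and put
\[
 h(y)\coloneqq\pr{G_y}{\sq_y}=\max_{G\subset M}\ \pr G{\sq_y}\geq0.
\]

\begin{lemma}\label{lem:h}
\leavevmode
\begin{enumerate}
\item The subobject $G_y$ comes from a reflexive factorization $V$ with
\[
 \mu^+(\ker V)\leq y-\rho+1,\qquad \mu^-(\cok V)\geq y+\rho-1.
\]
Moreover, $0\leq\deg_yG_y\leq Kp$ and $\rk V\leq K/\varepsilon$.
\item If $V'$ is $y'$-admissible and $|y'-y|\leq\rho/2$, then
$[V',\sq_y]\leq h(y)$.
\item Every interval of length $\rho/8$ in $[-t+\rho,t-\rho]$ contains an integer
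$y$ with
\begin{equation}\label{eq:second}
 h(y+r)-2h(y)+h(y-r)\leq O(1).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Reflexivity follows from Lemma~\ref{lem:fact}, as $Q_y$ has finite HN
slopes. The slope bounds follow from \ref{F3}, applied to the HN factors of
$Q_y$ and $G_y$. Finally,
$(\rho-1)\rk\cok V\leq\deg_yG_y\leq\deg_yM\leq Kp$.

(b) If $y'<y$, replace $V'$ by the kernel of its map onto the part $U$ of
$\cok V'$ with slopes $\leq y$. If $y'>y$, divide $V'$ by the part $U$ of
$\ker V'$ with slopes $>y$. The result is $y$-admissible. The slopes of $U$ lie
between $y$ and $y'$, so $\pr U{\sq_y}\leq0$ by Lemma~\ref{lem:basic}(a).

(c) By (a) and (b), $h(y\pm r)\geq\pr{G_y}{\sq_{y\pm r}}\geq h(y)-O(p)$. So
$h(y+r)-h(y)=O(p)$, uniformly in $y$. The sum of the left sides of
\eqref{eq:second} over the multiples of $r$ in the interval telescopes, and is
therefore $O(p)$. It has at least $\varepsilon p/(9r)$ terms.
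\end{proof}

\subsection{Construction of the connection}

\begin{proposition}\label{prop:h}
If $|y|\leq t-\rho$ and \eqref{eq:second} holds, then
$h(y)\leq\frac a2(t-y)^2+K\varepsilon p^2$.
\end{proposition}

\begin{proof}
Let $V$ be as in Lemma~\ref{lem:h}(a). We show that a bounded modification of
$V$ satisfies the hypotheses of Theorem~\ref{thm:frob}.

\medskip\noindent\textbf{Step 1.} \emph{There are an effective divisor $D$ of
bounded degree and an integrable connection
$\nabla\colon V\to V\otimes\Omega_Y(D)$ for which $\iota$ and $\pi$ are
horizontal.}

Let $\xi$ be a nonzero section of $T_Y(r)$. The canonical connections split
\eqref{eq:jet} for $M^{-1}$ and $M^0$, compatibly with $d$. So
$\widetilde V=\cD_\xi V$ is a factorization of $M\oplus M(-r)$. Denote its
structure maps by $(\iota_1,\iota_2)$ and $(\pi_1,\pi_2)$. By exactness of
$\cD_\xi$, we have $\ker\widetilde V\in\cF_{y-r}$ and
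$\cok\widetilde V\in\cT_y$. Since $\pi_1\iota_2=0$, there is a sheaf $V'$ with
\[
 \im\iota_2\subset V'\subset\ker\pi_1,\qquad
 V'/\im\iota_2\in\cT_y,\qquad \ker\pi_1/V'\in\cF_y.
\]
Then $V^\sharp=\widetilde V/V'$ with the maps $\iota_1,\pi_1$, and
$V^\flat=V'(r)$ with the maps $\iota_2,\pi_2$, are $y$-admissible factorizations
of $M$. In the Grothendieck group, put $P=V^\sharp-V$, so that
$V^\flat=V-P(r)$. Lemma~\ref{lem:h}(b) gives
\[
 h(y-r)+h(y+r)\geq[V^\sharp,\sq_{y-r}]+[V^\flat,\sq_{y+r}]
 =2h(y)+r^2\rk G_y+r\deg_{y-r/2}P.
\]
By \eqref{eq:second}, we get $\deg_{y-r/2}P\leq O(1)$.

Let $\varphi\colon V\to V^\sharp$ be the natural map, so that
$P=\cok\varphi-\ker\varphi$. Here $\ker\varphi\subset\ker V$, and $\cok\varphi$
is a quotient of $(\cok V)(-r)$. By Lemma~\ref{lem:h}(a),
\[
 \deg_{y-r/2}P\geq\tfrac\rho2(\rk\ker\varphi+\rk\cok\varphi).
\]
Hence $\varphi$ is injective, and its cokernel is torsion of bounded degree. So
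$V^\sharp\subset V(D_\xi)$ for an effective divisor $D_\xi$ of bounded degree.
The map $\cD_\xi V\to V^\sharp\subset V(D_\xi)$ is a connection along $\xi$ with
poles on $D_\xi$. It is compatible with $\iota$ and $\pi$ because
$\im\iota_2\subset V'\subset\ker\pi_1$.

Apply this to $n$ generically independent sections $\xi$. They are dependent
along a divisor of bounded degree, so we obtain $D$ and $\nabla$. The curvature
of $\nabla$ is a map $\cok V\to\ker V\otimes\Omega_Y^2(2D)$. It vanishes by the
slope gap in Lemma~\ref{lem:h}(a).

\medskip\noindent\textbf{Step 2.} \emph{With $Z=D_{\mathrm{red}}$, the sheaf $V$
is moderate.}

The rank is bounded. The slope bounds on $\ker V$ and $\cok V$ give
$\mu^\pm(V)=O(p)$, and then $h(y)\geq0$ and Lemma~\ref{lem:basic}(b) give
$\pr V{x^2}=O(p^2)$. Let $P$ be a quotient of $V|_Z$. Let $P_1\subset P$ be the
image of $M^{-1}$, and let $P_2=P/P_1$. By Lemma~\ref{lem:basic}(d),
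$\pr{P_1}{x^2}\geq-O(p)$. Since $\deg P_2$ is bounded, the kernel of $V\to P_2$
is a $y$-admissible factorization. The maximality of $h(y)$ thus gives
$\pr{P_2}{\sq_y}\geq0$. So $\hat\mu^-(V|_Z)\geq-O(p)$, and $(*)$ applies.

\medskip\noindent\textbf{Step 3.} \emph{For a general
$\partial\in H^0(T_Y(r))$, there is a moderate upper-tame lattice $U\supset V$
with $\deg(U/V)=O(1)$ and $\pr{U/V}{x^2}=O(p)$.}

Let $U^i$ be the lattice generated by $V$ under differential operators of order
$\leq i$, and put $U^{-1}=0$. As $U^i\subset V(iD)$, there is a bounded integer
$L\geq1$ such that the total length of $U^i/V$ at the generic points of $Z$ is at
most $Li$. So for some $m$ with $2L<m\leq4L$, the total length of $U^m/U^{m-1}$
is at most $2L<m$.

Let $z$ be a generic point of $Z$. The graded module
$\bigoplus_i(U^i/U^{i-1})\otimes\kappa(z)$ over $\Sym(T_Y\otimes\kappa(z))$ is a
finite sum of cyclic submodules generated in degree zero. Each has dimension less
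than $m$ in degree $m$. We now use a special case of Green's hyperplane
restriction theorem (\cite{Green}; \cite[Theorem 4.2.12]{BH}): if a standard
graded algebra $A$ over an infinite field has $\dim A_m\leq m$, then
$A_m=lA_{m-1}$ for a general $l\in A_1$. Since $T_Y(r)$ is globally generated,
Nakayama's lemma gives $U^m=U^{m-1}+\partial U^{m-1}$ at every $z$, for a general
$\partial$. In other words, $U=U^{m-1}$ is upper-tame.

In codimension one, $U$ is a quotient of $\cD^{\leq m-1}_Y\otimes V$, which is
filtered by quotients of sums of the sheaves $V(-ir)$ with $i<m$. So
$\hat\mu^-(U|_Z)\geq\hat\mu^-(V|_Z)-mr$. The remaining assertions follow from
$(*)$ and Lemma~\ref{lem:moderate}(a).

\medskip\noindent\textbf{Step 4.}
Let $\beta=\lim y/p$. The slope bounds of Lemma~\ref{lem:h}(a) hold for $U$ up to
$O(1)$, so $U$ is $(p\beta,p\beta)$-normal. Theorem~\ref{thm:frob} gives
\[
 [V,q_{y,y}]=[U,q_{p\beta,p\beta}]+o(p^2)\leq\tfrac a2(t-y)^2+o(p^2).
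\]
Finally, $h(y)=[V,q_{y,y}]-\frac12\rho^2\rk G_y$ and
$\rho^2|\rk G_y|\leq K\varepsilon p^2$.
\end{proof}

\subsection{Integration}

\begin{proof}[Proof of Theorems~\ref{thm:core} and~\ref{thm:main}]
By Lemma~\ref{lem:h}(c), we can choose boundedly many integers
$y_0<\dots<y_m$ in $[-t+\rho,t-\rho]$ that satisfy \eqref{eq:second}, with
$y_0\leq-t+2\rho$, $y_m\geq t-2\rho$ and $y_i-y_{i-1}\leq\rho/2$. Put
$G_i=G_{y_i}$, and
\[
 z_0=y_0,\qquad z_i=\tfrac12(y_{i-1}+y_i)\quad(1\leq i\leq m),\qquad
 z_{m+1}=y_m.
\]
We will estimate the additive functions
\[
 \Lambda_z(N)=\pr N{(x-z)^3/6}-\rho^2\deg_zN-\gamma_z(N).
\]

\medskip\noindent\textbf{Step 1.} \emph{For $1\leq i\leq m$, we have
$\Lambda_{z_i}(G_{i-1})\leq\Lambda_{z_i}(G_i)$.}

Write $z=z_i$, $\delta=y_i-z$, $\rho'=\sqrt{\rho^2-\delta^2}$ and
$q=q_{z-\rho',z+\rho'}$. Then
\[
 \sq_{y_{i-1}}=q+\delta(x-z),\qquad \sq_{y_i}=q-\delta(x-z).
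\]
By Lemma~\ref{lem:h}(a) and (b), $G_{i-1}$ and $G_i$ are subobjects of $M$ in
$\Coh^z$, and they maximize the pairings with these two polynomials among all
such subobjects. Moreover, $M/G_{i-1}$ and $M/G_i$ have no nonzero subobjects
with $\deg_z=0$. The object
$C=G_i/(G_i\cap G_{i-1})\subset M/G_{i-1}$ satisfies
$\pr C{\sq_{y_{i-1}}}\leq0\leq\pr C{\sq_{y_i}}$. Hence $\deg_zC=0$, so $C=0$ and
$G_i\subset G_{i-1}$.

Every subobject of $N=G_{i-1}/G_i$ pairs nonpositively with $\sq_{y_i}$, and
every quotient pairs nonnegatively with $\sq_{y_{i-1}}$. So the HN slopes of $N$
for $\nu_{\rho',z}$ lie in $[-\delta,\delta]$. Corollary~\ref{cor:weak} gives
$\Lambda_z(N)\leq0$.

\medskip\noindent\textbf{Step 2.} \emph{Both $\Lambda_{y_m}(G_m)$ and
$\Lambda_{y_0}(Q_{y_0})$ are at most $K\varepsilon p^3$.}

By \eqref{eq:class}, $\pr M{q_{y,y}}=\frac a2(t-y)^2-\frac b2(t+y)^2$. So
Proposition~\ref{prop:h} shows that $\pr{G_m}{\sq_{y_m}}$ and
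$-\pr{Q_{y_0}}{\sq_{y_0}}$ are at most $K\varepsilon p^2$. In both cases, with
$y=y_m$ or $y=y_0$, the HN factors $N$ therefore satisfy
\begin{equation}\label{eq:tail}
 \sum_N|\nu_{\rho,y}(N)|\deg_yN\leq K\varepsilon p^2.
\end{equation}
By Corollary~\ref{cor:weak}, it remains to show that
$|\nu_{\rho,y}(N)|\leq Kp$.

Let $N$ be the first factor of $G_m$, and suppose that its slope is $\geq p$.
Then $\deg_yN\leq K\varepsilon p$ by \eqref{eq:tail}. We have
$\mu^-(\cH^0N)\geq y+p$ by \ref{F3}, and $\cH^{-1}N\subset\ker d$ has slopes
$\leq-t+O(1)$. For small $\varepsilon$, both cohomology sheaves thus have rank
zero. So $N$ is a torsion sheaf, of the form $V/M^{-1}$ by
Lemma~\ref{lem:fact}. Lemma~\ref{lem:basic}(d) gives
$\nu_{\rho,y}(N)=\hat\mu(N)-y\leq Kp$.

Now let $N$ be the last factor of $Q_{y_0}$, and suppose that its slope is
$\leq-p$. Then $\mu^+(\cH^{-1}N)\leq y-p$, and $\cH^0N$ is a quotient of
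$\cok d$. As before, $N$ is a torsion sheaf. It is a quotient of $M^0$, so its
slope is $\geq-Kp$ by Lemma~\ref{lem:basic}(d).

\medskip\noindent\textbf{Step 3.}
Steps 1 and 2 give
\[
 \Lambda_{z_0}(M)\leq K\varepsilon p^3
 +\sum_{i=0}^m\bigl(\Lambda_{z_i}(G_i)-\Lambda_{z_{i+1}}(G_i)\bigr).
\]
For $z\in[z_i,z_{i+1}]$ we have $|z-y_i|\leq\rho/4$. By Lemma~\ref{lem:h}(a) and
Proposition~\ref{prop:h},
\[
 -\frac d{dz}\Lambda_z(G_i)=\pr{G_i}{q_{z,z}}-(\rho^2+g)\rk G_i
 \leq\frac a2(t-z)^2+K\varepsilon p^2.
\]
Integrating, we obtain
$\Lambda_{z_0}(M)\leq\frac a6(2t)^3+K\varepsilon p^3$. On the other hand,
$\gamma_{z_0}(M)=O(p)$ and $|z_0+t|\leq2\rho$, so \eqref{eq:class} gives
\[
 \Lambda_{z_0}(M)\geq\pr M{(x+t)^3/6}-K\varepsilon p^3
 =\frac a6(2t)^3+\mathsf d\,p^3-K\varepsilon p^3.
\]
Hence $\mathsf d\leq K\varepsilon$. Letting $\varepsilon\to0$ proves
Theorem~\ref{thm:core}, and Theorem~\ref{thm:main} follows by
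Lemma~\ref{lem:reduce}.
\end{proof}

\section{Applications}

\subsection{Optimality}
The examples below are of the type considered in \cite{MS}. We choose the
polarization so that the sheaf has no walls at all.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $X=\PP_{\PP^{n-1}}(\cO\oplus\cO(m))$, let $L$ be the pullback of the
hyperplane class, and let $D\simeq\PP^{n-1}$ be the section with normal bundle
$\cO(-m)$. The nef cone of the toric variety $X$ is spanned by $L$ and
$D_\infty=D+mL$. So $H=L+2D_\infty$ is very ample, and $H|_D=\cO(1)$. By the
toric Euler sequence, $T_X$ is a quotient of
$\cO(L)^{\oplus n}\oplus\cO(D)\oplus\cO(D_\infty)$. Since
$D+mH=(2m+1)D_\infty$, the bundle $T_X(m)$ is globally generated, and
$\tau\leq m$.

Take $B=\frac m2H$ and $E=\cO_D$. From $\ch(E)=1-e^{-D}$ we compute
\[
 (v_0^B,v_1^B,v_2^B,v_3^B)(E)=\bigl(0,\,1,\,0,\,\tfrac{m^2}{24}\bigr).
\]
As $L^n=0$, the number $H^n$ is even, so $v_1^B$ takes integer values. A
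subobject of $E$ in $\Coh^{H,B}(X)$ with $v_1^B=0$ is a sheaf supported in
codimension $\geq2$, and is zero because $E$ is pure. The quotient by any other
subobject has $v_1^B=0$, and so has slope $+\infty$. Thus $E$ is
$\nu_{\alpha,B}$-semistable of slope zero for every $\alpha>0$. We have
$\Del_B(E)=1$ and
\[
 v_3^B(E)-\frac{\alpha^2}6v_1^B(E)=\frac{m^2-4\alpha^2}{24}.
\]
The quotient $T_X|_D\to\cO_D(-m)$ shows that $\tau\geq m$. Hence $\tau=m$, and
\eqref{eq:zero} is an equality for all $\alpha\leq\tau/2$.
\end{proof}

\subsection{The original BMT inequality}

\begin{proof}[Proof of Corollaries~\ref{cor:large} and~\ref{cor:nef}]
We have $\mathsf c(\alpha)=0$ for $\alpha\geq\tau/2$. If $mH$ is very ample, then
$\Omega_X^{n-1}(nm)$ is globally generated, because $\Omega^{n-1}_{\PP^N}(n)$ is.
If also $vH-K_X$ is nef, the isomorphism
$T_X\simeq\Omega_X^{n-1}\otimes\omega_X^{-1}$ shows that
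$T_X\langle(nm+v)H\rangle$ is nef. So $\tau\leq\max\{nm+v,0\}$, which proves
Corollary~\ref{cor:large}. Under either hypothesis of Corollary~\ref{cor:nef},
$\tau(X,H)=0$ for every $H$.
\end{proof}

\begin{thebibliography}{BMSZ17}

\bibitem[AS04]{AS} A.~Ageev and M.~Sviridenko, \emph{Pipage rounding: a new
method of constructing algorithms with proven performance guarantee}, J. Comb.
Optim. \textbf{8} (2004), 307--328.

\bibitem[BMS16]{BMS} A.~Bayer, E.~Macr\`i and P.~Stellari, \emph{The space of
stability conditions on abelian threefolds, and on some Calabi--Yau threefolds},
Invent. Math. \textbf{206} (2016), 869--933.

\bibitem[BMT14]{BMT} A.~Bayer, E.~Macr\`i and Y.~Toda, \emph{Bridgeland stability
conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic
Geom. \textbf{23} (2014), 117--163.

\bibitem[BMSZ17]{BMSZ} M.~Bernardara, E.~Macr\`i, B.~Schmidt and X.~Zhao,
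\emph{Bridgeland stability conditions on Fano threefolds}, \'Epijournal G\'eom.
Alg\'ebrique \textbf{1} (2017), Art.~2.

\bibitem[BH93]{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings},
Cambridge University Press, 1993.

\bibitem[CF26]{CF} Y.~Cheng and S.~Feyzbakhsh, \emph{Stability conditions on
threefolds}, preprint (2026), arXiv:2607.04788.

\bibitem[GL73]{GL} R.~G\'erard and A.~H.~M.~Levelt, \emph{Invariants mesurant
l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations
diff\'erentielles lin\'eaires}, Ann. Inst. Fourier \textbf{23} (1973), 157--195.

\bibitem[Gre89]{Green} M.~Green, \emph{Restrictions of linear series to
hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math.
\textbf{1389}, Springer, 1989, 76--86.

\bibitem[JP15]{JP} K.~Joshi and C.~Pauly, \emph{Hitchin--Mochizuki morphism,
opers and Frobenius-destabilized vector bundles over curves}, Adv. Math.
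\textbf{274} (2015), 39--75.

\bibitem[JRXY06]{JRXY} K.~Joshi, S.~Ramanan, E.~Z.~Xia and J.-K.~Yu, \emph{On
vector bundles destabilized by Frobenius pull-back}, Compos. Math. \textbf{142}
(2006), 616--630.

\bibitem[Kat70]{Katz} N.~Katz, \emph{Nilpotent connections and the monodromy
theorem: applications of a result of Turrittin}, Publ. Math. Inst. Hautes
\'Etudes Sci. \textbf{39} (1970), 175--232.

\bibitem[Kos20]{Kos:nef} N.~Koseki, \emph{Stability conditions on threefolds with
nef tangent bundles}, Adv. Math. \textbf{372} (2020), 107316.

\bibitem[Kos23]{Kos:BG} N.~Koseki, \emph{On the Bogomolov--Gieseker inequality in
positive characteristic}, Int. Math. Res. Not. IMRN (2023), 20784--20811.

\bibitem[LR23]{LR} M.~Lahoz and A.~Rojas, \emph{Chern degree functions}, Commun.
Contemp. Math. \textbf{25} (2023).

\bibitem[Lan04]{Lan} A.~Langer, \emph{Semistable sheaves in positive
characteristic}, Ann. of Math. (2) \textbf{159} (2004), 251--276.

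\bibitem[Li19]{Li:Fano} C.~Li, \emph{Stability conditions on Fano threefolds of
Picard number $1$}, J. Eur. Math. Soc. \textbf{21} (2019), 709--726.

\bibitem[Li25]{Li:real} C.~Li, \emph{A real reduction of the manifold of
Bridgeland stability conditions}, preprint (2025), arXiv:2506.21995.

\bibitem[LLPZ26]{LLPZ} C.~Li, Z.~Liu, A.~Perry and X.~Zhao, \emph{Generalized
Bogomolov--Gieseker inequalities via Frobenius}, preprint (2026),
arXiv:2610.18595.

\bibitem[LLSZ]{LLSZ} C.~Li, Z.~Liu, B.~Sung and X.~Zhao, \emph{Stability
conditions and inequalities for higher Chern characters}, preprint, as cited in
\cite{LLPZ}.

\bibitem[LM26]{LM} Z.~Liu and T.~Mao, \emph{Tilt-stability on singular schemes
and Bogomolov--Gieseker-type inequalities}, preprint (2026), arXiv:2605.13808.

\bibitem[Mac14]{Mac} E.~Macr\`i, \emph{A generalized Bogomolov--Gieseker
inequality for the three-dimensional projective space}, Algebra Number Theory
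\textbf{8} (2014), 173--190.

\bibitem[MS19]{MS} C.~Martinez and B.~Schmidt, \emph{Bridgeland stability on blow
ups and counterexamples}, with an appendix by O.~Das, Math. Z. \textbf{292}
(2019), 1495--1510.

\bibitem[OAI26]{OAI} OpenAI, \emph{Prescribed large-volume charges on threefolds
with trivial canonical bundle}, preprint (2026), github.com/openai/math.

\bibitem[Rek26]{Rek} N.~Rekuski, \emph{An asymptotic $\Gamma$-BMT inequality},
preprint (2026), arXiv:2610.31399.

\bibitem[Sch17]{Sch} B.~Schmidt, \emph{Counterexample to the generalized
Bogomolov--Gieseker inequality for threefolds}, Int. Math. Res. Not. IMRN (2017),
2562--2566.

\bibitem[SB98]{SB} N.~I.~Shepherd-Barron, \emph{Semi-stability and reduction mod
$p$}, Topology \textbf{37} (1998), 659--664.

\bibitem[Sun08]{Sun} X.~Sun, \emph{Direct images of bundles under Frobenius
morphism}, Invent. Math. \textbf{173} (2008), 427--447.

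\end{thebibliography}
\end{document}
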